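\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}

\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Cr}{\operatorname{Cr}}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\Char}{\operatorname{char}}
\newcommand{\ed}{\operatorname{ed}}
\newcommand{\Sym}{\operatorname{S}}
\newcommand{\Alt}{\operatorname{A}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\PSL}{\operatorname{PSL}}
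\newcommand{\sep}{\mathrm{sep}}

\begin{document}

\title{The Cremona group determines its rank in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Cr_n(k)$ be the group of birational transformations of $\bbP^n$
over a field $k$. By theorems of S.~Cantat and J.~Xie, if $\Char(k) = 0$,
then the abstract group $\Cr_n(k)$ embeds in $\Cr_m(k)$ only when
$n \leqslant m$. We prove this over every field, finite fields included.
The same argument shows that the symmetric group $\Sym_m$ can act
faithfully on a complex rationally connected variety of dimension $d$
only when $m \leqslant 2d+2$.
\end{abstract}

\maketitle

{\bf I. Introduction.} The Cremona group $\Cr_n(k)$ of rank $n$ is the
group of birational transformations of $\bbP^n$ over a field $k$.
A basic question about these groups is whether different ranks
give non-isomorphic groups. In characteristic zero it is answered by
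the following theorem.

\begin{thm} \label{thm.cantat} {\rm (S.~Cantat, 2014; S.~Cantat and J.~Xie, 2018)}
Let $k$ and $k'$ be fields of characteristic $0$. If $\Cr_n(k)$ is
isomorphic to a subgroup of $\Cr_m(k')$, then $n \leqslant m$.
\end{thm}

Cantat~\cite{cantat} proved this for $k = k' = \bbC$ by studying
birational actions of $\PGL_{n+1}(\bbC)$. Cantat and Xie~\cite{cx}
treated arbitrary fields of characteristic zero by applying $p$-adic
analysis to actions of finite index subgroups of $\SL_{n+1}(\bbZ)$.
Over $\bbC$ the rank can also be read off from the finite abelian
subgroups. This was shown by J.~Xu~\cite{xu}, using a fixed point theorem
of O.~Haution~\cite{haution}; see also the work of J.~Koll\'ar and
Z.~Zhuang~\cite{kz}.

The first two arguments belong to characteristic zero. The third needs
equivariant resolution of singularities, which is not available in
positive characteristic. It also needs enough roots of unity in $k$, and
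$\F_2$ has none other than $1$. To the best of our knowledge, the question has
remained open in positive characteristic, apart from small ranks.
In this paper we settle it for every field. The tool is a fixed point
theorem for wild group actions, stated in terms of valuations, so that
no resolution of singularities is required.

\medskip
{\bf II. Notational conventions.}
Throughout, $p$ is a prime and $G$ is a finite group. The largest
normal $p$-subgroup of $G$ is denoted by $O_p(G)$.
A {\em $p$-chain} of length $r$ in $G$ consists of subgroups
\[ G = N_0 \supseteq N_1 \supseteq \dots \supseteq N_r
\quad \text{and} \quad
1 = P_0 \subseteq P_1 \subseteq \dots \subseteq P_r \, , \]
where $P_i$ is a normal $p$-subgroup of $N_i$ for each $i$.
We call the chain {\em radical} if the $P_i$ are distinct and
$P_i = O_p(N_i)$ for $0 \leqslant i \leqslant r$. This is a variant of
the chains used by G.~R.~Robinson~\cite{robinson} to define the $p$-local
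rank of a finite group.

For a valuation ring $R$ of a field $L$, we write $\fm_R$ for the
maximal ideal and $\kappa(R)$ for the residue field. Valuations may have
any rank, and $R = L$ is allowed. If $\overline{R}$ is a valuation ring of
$\kappa(R)$, then its preimage in $R$ is a valuation ring of $L$ with
residue field $\kappa(\overline{R})$. Our reference for henselization
and ramification theory is~\cite[Chapter 5]{ep}.

Fix a $p$-chain in $G$, and let $G$ act on a field $L \supseteq k$ by
$k$-automorphisms. A {\em fixed flag} of $L/k$ is a sequence of valuation
rings $R_0 \supseteq R_1 \supseteq \dots \supseteq R_r$ of $L$ such that

\smallskip
(F1) for each $i$, the group $N_i$ preserves $R_i$, and $P_i$ acts trivially
on $\kappa(R_i)$;

\smallskip
(F2) the ring $R_i \cap k$ does not depend on $i$, and its residue field
has characteristic $p$.

\smallskip
\noindent
The inclusions need not be strict. If $E$ is a $G$-stable intermediate
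field of $L/k$, then the rings $R_i \cap E$ form a fixed flag of $E/k$.

By a {\em $G$-curve} over an algebraically closed field $k'$ we mean a
finitely generated field extension $L/k'$ of transcendence degree $1$,
with a faithful action of $G$ by $k'$-automorphisms.

Following~\cite{djs}, we call a normal projective variety $Y$ over an
algebraically closed field {\em separably rationally connected} if there
is a morphism $\gamma$ from $\bbP^1$ to the smooth locus of $Y$ such that
$\gamma^* T_Y$ is ample. Projective spaces have this property. For smooth
$Y$ in characteristic zero it is equivalent to rational connectedness.

Finally, let $V$ be a faithful representation of $G$ over $k$. The
{\em essential dimension} $\ed_k(G)$ is the least value of $\trdeg_k(E)$,
where $E$ ranges over the $G$-stable intermediate fields of $k(V)/k$ on
which $G$ acts faithfully. It does not depend on $V$, and it does not
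increase when $k$ is enlarged; see~\cite{br} and~\cite[Sections 1 and 2]{er}.

\medskip
{\bf III. Main results.}

\begin{thm} \label{thm.main1}
Let $k$ and $k'$ be fields of characteristic $p > 0$, let $q$ be a power
of $p$, and let $m, n \geqslant 1$.

\smallskip
{\rm (a)} If $\Cr_n(k)$ is isomorphic to a subgroup of $\Cr_m(k')$, then
$n \leqslant m$.

\smallskip
{\rm (b)} If $\PSL_{n+1}(\F_q)$ is isomorphic to a subgroup of
$\Cr_m(k')$, then $n \leqslant m$.
\end{thm}

Together with Theorem~\ref{thm.cantat}, part (a) shows that for every
field $k$ the groups $\Cr_1(k), \Cr_2(k), \Cr_3(k), \dots$ are pairwise
non-isomorphic. Part (b) is sharp whenever $k'$ contains $\F_q$.
Both parts are consequences of the next theorem.

\begin{thm} \label{thm.main2}
Let $X$ be a smooth projective separably rationally connected variety
over an algebraically closed field $k$ of characteristic $p$ or $0$.
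Let $G \subset \Bir(X)$ be a finite group having a radical $p$-chain of
length $r$. Then $\dim(X) \geqslant r$. More generally,
$\trdeg_k(E) \geqslant r$ for every $G$-stable intermediate field $E$ of
$k(X)/k$ on which $G$ acts faithfully.
\end{thm}

Theorem~\ref{thm.main2} also has applications to symmetric groups and to
essential dimension.

\begin{thm} \label{thm.main3}
{\rm (a)} Let $X$ be a smooth projective separably rationally connected
variety of dimension $d$ over an algebraically closed field of
characteristic $0$ or $2$. If $\Sym_m$ embeds in $\Bir(X)$, then
$m \leqslant 2d+2$.

\smallskip
{\rm (b)} If $\Char(k) = 2$, then
$\ed_k(\Sym_m) \geqslant \lfloor (m-1)/2 \rfloor$.

\smallskip
{\rm (c)} If $\Char(k) = 2$, then $\ed_k(\GL_n(\F_2)) = n-1$ for every
$n \geqslant 2$. In particular, $\ed_k(\Alt_8) = 3$.
\end{thm}

In characteristic zero, L.~Esser, L.~Ji and J.~Moraga~\cite{ejm} bounded
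$m$ by a quadratic function of $d$, and Koll\'ar and
Zhuang~\cite[Section 5]{kz} improved this to $m \leqslant 4d+1$.
Part (b) is a counterpart of the inequality
$\ed_k(\Sym_m) \geqslant \lfloor m/2 \rfloor$ of J.~Buhler and
Z.~Reichstein~\cite{br}, whose proof requires $\Char(k) \neq 2$;
see~\cite{er}. The earlier lower bounds known to us in characteristic $2$
are of size about $m/3$; see~\cite[Section 5]{kang}.

\medskip
{\bf IV. Proof of Theorem~\ref{thm.main2}: the plan.}
The argument follows the pattern of the fixed point method of
Z.~Reichstein and B.~Youssin~\cite{ry}. In that method the Going Down
Theorem of J.~Koll\'ar and E.~Szab\'o~\cite[Proposition A.2]{ry} carries
a fixed point from the source of an equivariant rational map to its
target. We will carry a fixed flag instead, and the source will be a
curve. There are three steps.

\begin{prop} \label{prop.curve}
Let $k$ be an algebraically closed field of characteristic $p$ or $0$.
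For every $p$-chain in $G$ there exist an algebraically closed field
$k' \supseteq k$ and a $G$-curve $L$ over $k'$ such that $L/k$ has a
fixed flag.
\end{prop}

\begin{prop} \label{prop.down}
Let $X$ and $k$ be as in Theorem~\ref{thm.main2}, and let
$G \subset \Bir(X)$ be finite. Then $k(X)/k$ has a fixed flag for every
$p$-chain in $G$.
\end{prop}

\begin{prop} \label{prop.count}
Let $G$ act faithfully, by $k$-automorphisms, on a field $E$ of finite
transcendence degree over $k$. If $E/k$ has a fixed flag for a radical
$p$-chain of length $r$, then $\trdeg_k(E) \geqslant r$.
\end{prop}

Most of the work goes into Proposition~\ref{prop.curve}. A long flag can
exist on a curve only if the valuations are non-trivial on the constant
field $k'$. We therefore need ramification which is not destroyed by
passing to algebraically closed constants. Wild ramification with
inseparable residue field extension has this property.

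To pass from the curve to $X$ we use the following theorem of
A.~J.~de~Jong and J.~Starr~\cite{djs}. In characteristic zero it is due
to T.~Graber, J.~Harris and J.~Starr~\cite{ghs}.

\begin{thm} \label{thm.djs}
Let $C$ be a smooth irreducible projective curve over an algebraically
closed field. A proper flat morphism to $C$ whose geometric generic fiber
is a normal separably rationally connected variety has a section.
\end{thm}

The idea of extracting fixed points from this theorem is due to Koll\'ar,
who applied it to cyclic groups; see~\cite{debarre}.
The proof of Proposition~\ref{prop.count} is related to the valuation
argument in~\cite[Section 5]{br}, and to the use of groups without normal
$p$-subgroups in~\cite{brv}.

\medskip
{\bf V. Construction of the curve $L$.}
We start with a standard way of extending constants. Let $k_1$ be an
algebraically closed field, let $k_2$ be an algebraic closure of $k_1(t)$,
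and let $F/k_1$ be a field extension. Write $Fk_2$ for the fraction field
of the domain $F \otimes_{k_1} k_2$. For every $a \in k_1$, the field
$Fk_2$ has a valuation ring $B_a$ such that
\begin{equation} \label{e.gauss}
F \subset B_a, \qquad t - a \in \fm_{B_a}, \qquad
F \xrightarrow{\ \sim\ } \kappa(B_a) \, .
\end{equation}
To see this, choose a valuation ring $A$ of $k_2$ lying over
$k_1[t]_{(t-a)}$. Its residue field is $k_1$. Let $B_a$ be the
localization of $F \otimes_{k_1} A$ at the maximal ideal
$F \otimes_{k_1} \fm_A$. A non-zero element of $F \otimes_{k_1} k_2$ can be
written as $\sum f_j \otimes c_j$, with the $f_j$ linearly independent
over $k_1$. Dividing it by a $c_j$ of least value gives a unit of $B_a$.
Hence every non-zero element of $Fk_2$ is a unit of $B_a$ times an element
of $k_2$, and $B_a$ is a valuation ring satisfying~\eqref{e.gauss}.

The first lemma creates wild inertia.

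\begin{lem} \label{lem.wild}
Let $P$ be a normal $p$-subgroup of a finite group $N$, and set $H = N/P$.
Let $M$ be an $H$-curve over an algebraically closed field $k_1$ of
characteristic $p$. Then there exist an $N$-curve $L$ over $k_2$, an
$N$-equivariant $k_1$-embedding $M \subset L$, and an $N$-stable valuation
ring $R$ of $L$ containing $M$, such that $\kappa(R)$ is purely
inseparable over $M$. In particular, $P$ acts trivially on $\kappa(R)$.
\end{lem}

\begin{proof}
Set $F = M^H$, and let $K$ be the henselization of $Fk_2$ with respect to
$B_0$. Fix embeddings $M \subset F^{\sep} \subset K^{\sep}$. Let
$\Gamma = \Gal(K^{\sep}/K)$, and let $I \subset \Gamma$ be the inertia
group. The fixed field of $I$ is $KF^{\sep}$, and its residue field is
$F^{\sep}$. Restriction to $M$ gives a surjection
$\overline{\rho} \colon \Gamma \to H$ which is trivial on $I$.

\smallskip
{\em Claim.} The map $\overline{\rho}$ lifts to a continuous homomorphism
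$\rho \colon \Gamma \to N$ with $\rho(I) = P$.

\smallskip
We argue by induction on $|P|$, the case $P = 1$ being clear. If
$P \neq 1$, let $U$ be minimal among the non-trivial normal subgroups of
$N$ contained in the center of $P$. Under conjugation $U$ is a simple
$\F_p[H]$-module, and $\Gamma$ acts on it through $\overline{\rho}$.
By induction, $\overline{\rho}$ lifts to $\rho' \colon \Gamma \to N/U$ with
$\rho'(I) = P/U$. Since $\Char(K) = p$, the group $\Gamma$ has
cohomological $p$-dimension at most $1$. Hence $\rho'$ lifts to some
$\rho_0 \colon \Gamma \to N$; see~\cite[I.3.4 and II.2.2]{serre}.

For every continuous cocycle $c \colon \Gamma \to U$, the product
$\rho = c \rho_0$ is again a lift of $\rho'$. Suppose that $c$ does not
vanish on $J := I \cap \ker(\rho_0)$. Then $\rho(I) \cap U$ contains
$c(J)$ and so is non-trivial. It is normalized by $\rho(\Gamma)$, which
maps onto $H$. As $U$ is simple, $\rho(I)$ contains $U$, and therefore
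$\rho(I) = P$.

It remains to find such a $c$. The restriction of a cocycle to $I$ is a
homomorphism $I \to U$. Only finitely many homomorphisms $I \to U$ vanish
on $J$, because $J$ has finite index in $I$. So it is enough to construct
infinitely many cocycles with distinct restrictions to $I$.

By Galois descent, the diagonal action of $H$ on $U \otimes_{\F_p} M$ has a
non-zero invariant vector $w$. Let $w_1, \dots, w_s \in M$ be its
coordinates in an $\F_p$-basis of $U$, numbered so that $w_1 \neq 0$.
The field $F$ is imperfect, and an element of $F \setminus F^p$ is not a
$p$th power in the separable extension $F^{\sep}$. After multiplying $w$ by
such an element if necessary, we may assume that $w_1$ is not a $p$th
power in $F^{\sep}$. Let $\wp$ be the endomorphism of
$U \otimes_{\F_p} K^{\sep}$ induced by $x \mapsto x^p - x$ on the second
factor. It is surjective and $\Gamma$-equivariant, and its kernel is $U$.
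For each $j \geqslant 1$ choose $y_j$ with
\[ \wp(y_j) = t^{-pj} w \, . \]
The right hand side is $\Gamma$-invariant, so
$c_j(\sigma) := \sigma(y_j) - y_j$ is a continuous cocycle with values in $U$.

Suppose that $c_j$ and $c_l$ agree on $I$, where $l < j$. Then the first
coordinate $z$ of $t^j(y_j - y_l)$ lies in $KF^{\sep}$ and satisfies
\[ z^p - t^{(p-1)j} z = (1 - t^{p(j-l)}) \, w_1 \, . \]
Thus $z$ is integral, and its residue is a $p$th root of $w_1$ in
$F^{\sep}$. This contradicts the choice of $w$. The $c_j$ therefore have
distinct restrictions to $I$, and the claim is proved.

The homomorphism $\rho$ is surjective, since its image contains $P$ and
maps onto $H$. Let $K'/K$ be the corresponding Galois extension, with group
$N$. Since $K$ is henselian, its valuation ring has a unique extension $R'$
to $K'$, and $R'$ is $N$-stable. The inertia group of $K'/K$ is
$\rho(I) = P$, and the inertia field is $KM$. Hence $\kappa(R')$ is purely
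inseparable over $M$. The field $K'$ has transcendence degree $1$ over
$k_2$. Take for $L$ the subfield generated by $k_2$, $M$ and the conjugates
of a primitive element of $K'/K$, and set $R = R' \cap L$.
\end{proof}

The second lemma enlarges the group.

\begin{lem} \label{lem.enlarge}
Let $N$ be a subgroup of $G$, and let $M$ be an $N$-curve over an
algebraically closed field $k_1$. Then there exist a $G$-curve $L$ over
$k_2$, an $N$-stable valuation ring $R$ of $L$ containing $k_1$, and an
$N$-equivariant $k_1$-isomorphism $\kappa(R) \simeq M$.
\end{lem}

\begin{proof}
Set $F = M^N$ and $e = |G|$. Embed $G$ in $\Sym_e$ by the regular action,
so that $N$ acts freely on $\{ 1, \dots, e \}$. The extension $M/F$ has
infinitely many primitive elements. We can thus choose distinct primitive
elements $\alpha_1, \dots, \alpha_e$ with $g(\alpha_j) = \alpha_{g(j)}$ for
all $g \in N$. Put $f_0(T) = \prod_j (T - \alpha_j) \in F[T]$.
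The field $F$ is Hilbertian~\cite[Theorem 13.4.2]{fj}, so there is also a
monic separable polynomial $f_1 \in F[T]$ of degree $e$ with Galois group
$\Sym_e$. Let $L$ be the splitting field of
\[ f := (1-t) f_0 + t f_1 \]
over $Fk_2$.

For $a = 0, 1$, the monic polynomial $f$ has coefficients in the ring $B_a$
of~\eqref{e.gauss} and reduces to the separable polynomial $f_a$. Consider
a valuation ring of $L$ lying over $B_a$. By Hensel's lemma it is
unramified, and its residue field is the splitting field of $f_a$.
Reduction matches the roots of $f$ with those of $f_a$, and it identifies
the decomposition group with the Galois group of $f_a$.

Taking $a = 1$, we see that $\Gal(L/Fk_2)$ is the full symmetric group on
the roots of $f$. Now let $R$ lie over $B_0$. Identify $\kappa(R)$ with $M$
over $F$, and let $\beta_j$ be the root of $f$ reducing to $\alpha_j$.
The group $G \subset \Sym_e$ acts faithfully on $L$ by permuting
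$\beta_1, \dots, \beta_e$. For this action the decomposition group of $R$
is $N$, and the map $R \to M$ is $N$-equivariant.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.curve}]
Assume first that $\Char(k) = p$. We construct, by induction on $r$, a
$G$-curve $L$ and a fixed flag with $R_0 = L$ and $k \subset R_r$.
For $r = 0$ we only need a $G$-curve. It is supplied by
Lemma~\ref{lem.enlarge}, with $N = 1$ and $M = k(x)$.

Let $r \geqslant 1$. The groups $N_i/P_1$ and $P_i/P_1$, for
$1 \leqslant i \leqslant r$, form a $p$-chain of length $r-1$ in $N_1/P_1$.
By induction there is an $N_1/P_1$-curve $M$, over an algebraically closed
extension of $k$, with valuation rings
\[ M = R_1'' \supseteq \dots \supseteq R_r'' \supseteq k \]
satisfying (F1) for $1 \leqslant i \leqslant r$.

Lemma~\ref{lem.wild} gives an $N_1$-curve $L'$ and an $N_1$-stable
valuation ring $R' \supset M$ of $L'$, with $\kappa(R')$ purely inseparable
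over $M$. Each $R_i''$ extends uniquely to $\kappa(R')$, and the resulting
extension of residue fields is purely inseparable. Hence the extended rings
still satisfy (F1). So do their preimages in $R'$, which we denote by
\[ R' = R_1' \supseteq \dots \supseteq R_r' \supseteq k \, . \]
Next apply Lemma~\ref{lem.enlarge} to $N_1 \subset G$ and to $L'$. We
obtain a $G$-curve $L$ and an $N_1$-stable valuation ring $R$ of $L$ with
residue field $L'$. Let $R_i \subset R$ be the preimage of $R_i'$ for
$i \geqslant 1$, and let $R_0 = L$. These rings form the required flag.

Now assume that $\Char(k) = 0$. Choose a valuation ring $\Lambda$ of $k$
whose residue field $\ell$ has characteristic $p$. Then $\ell$ is
algebraically closed. By the previous case there is a $G$-curve
$\overline{L}$ over an algebraically closed field $\ell' \supseteq \ell$,
with a fixed flag
$\overline{L} = \overline{R}_0 \supseteq \dots \supseteq \overline{R}_r
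\supseteq \ell$. There is an algebraically closed valued extension $k'$ of
$(k, \Lambda)$ with residue field $\ell'$. Indeed, adjoin to $k$ one variable
for each member of a transcendence basis of $\ell'/\ell$, take the Gauss
valuation, and pass to the algebraic closure.

Choose $x \in \overline{L}^G$ such that $\overline{L}^G$ is separable over
$\ell'(x)$. Let $K$ be the henselization of a rational function field in
one variable over $k'$, with respect to the Gauss valuation, and identify
its residue field with $\ell'(x)$. Finite unramified extensions of $K$
correspond functorially to finite separable extensions of $\ell'(x)$.
Thus $\overline{L}$ is the residue field of an unramified extension
$K'/K$, and the $G$-action lifts to $K'$. The preimages of the
$\overline{R}_i$ are valuation rings of $K'$ satisfying (F1). Each of them
meets $k$ in $\Lambda$, since $\overline{R}_i \supseteq \ell$. So they form a
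fixed flag of $K'/k$. Finally, $K'$ has transcendence degree $1$ over $k'$.
It therefore contains a $G$-stable subfield $L$ which is a $G$-curve over
$k'$, and we restrict the flag to $L$.
\end{proof}

{\bf VI. End of the proof of Theorem~\ref{thm.main2}.}

\begin{proof}[Proof of Proposition~\ref{prop.down}]
Let $L/k'$ and $R_0 \supseteq \dots \supseteq R_r$ be given by
Proposition~\ref{prop.curve}.

Let $S$ be a finite $G$-stable subset of $k(X)^*$. Denote by $Y_S$ the
normalization of the closure of the image of the rational map
\[ X \dashrightarrow \prod_{g \in G} X \times \prod_{f \in S} \bbP^1, \qquad
x \mapsto \big( (gx)_{g \in G}, \, (f(x))_{f \in S} \big) \, . \]
The group $G$ acts regularly on $Y_S$, by permuting the factors. Every
$f \in S$ defines a morphism $Y_S \to \bbP^1$. Projection to the factor
$g = 1$ is a birational morphism $Y_S \to X$. It is an isomorphism over the
complement of a closed subset of $X$ of codimension at least $2$. A general
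deformation of a morphism $\gamma \colon \bbP^1 \to X$ with $\gamma^* T_X$
ample avoids this subset~\cite[Proposition II.3.7]{kollar}, and ampleness is
an open condition. Hence $Y_S$ is separably rationally connected in the sense
of Section~II.

The twist $(Y_S \times_k \Spec L)/G$ is a projective variety over $L^G$,
and it becomes isomorphic to $Y_S \times_k \Spec L$ over $L$. Since $L^G$
is the function field of a smooth projective curve over $k'$, this twist is
the generic fiber of a flat projective family over that curve. By
Theorem~\ref{thm.djs} it has an $L^G$-point. Equivalently, there is a
$G$-equivariant $k$-morphism $\Spec L \to Y_S$.

Let $A_S \subset k(X)$ be the local ring of $Y_S$ at the image of this
morphism. It is $G$-stable, and we have a $G$-equivariant
$k$-homomorphism
\[ \varphi_S \colon A_S \to L \]
whose kernel is the maximal ideal. Set $A_{S,i} = \varphi_S^{-1}(R_i)$.
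We claim that
\begin{equation} \label{e.either}
f \in A_{S,i} \quad \text{or} \quad f^{-1} \in A_{S,i}
\qquad \text{for every } f \in S .
\end{equation}
Indeed, since $f$ is a morphism $Y_S \to \bbP^1$, one of $f$ and $f^{-1}$
lies in $A_S$; call it $h$. If $\varphi_S(h) \notin R_i$, then
$\varphi_S(h) \neq 0$. In this case $h$ is a unit of $A_S$, and
$\varphi_S(h^{-1}) \in R_i$.

We now let $S$ vary. The sets $S$ form a directed system under inclusion.
Choose an ultrafilter on it containing $\{ S \mid S \supseteq S_0 \}$ for
every $S_0$, and use the words ``almost all'' with respect to this
ultrafilter. Define
\[ Q_i := \{ f \in k(X) \mid f \in A_{S,i} \text{ for almost all } S \} \, . \]
Then $Q_0 \supseteq \dots \supseteq Q_r$ are subrings of $k(X)$, and
by~\eqref{e.either} they are valuation rings. Each $A_{S,i}$ is $N_i$-stable
and meets $k$ in $R_i \cap k$. The same is thus true of $Q_i$.

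It remains to check that $P_i$ acts trivially on $\kappa(Q_i)$. Let
$g \in P_i$ and $f \in Q_i$, and put $h = g(f) - f$. Since $g$ acts trivially
on $\kappa(R_i)$, we have $\varphi_S(h) \in \fm_{R_i}$ for almost all $S$.
For such $S$ the element $h$ is not a unit of $A_{S,i}$. Hence $h$ is not a
unit of $Q_i$, that is, $h \in \fm_{Q_i}$. So the $Q_i$ form a fixed flag of
$k(X)/k$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.count}]
Let $R_0 \supseteq \dots \supseteq R_r$ be the fixed flag. We first show that
all of these inclusions are strict. Suppose that $R_{i-1} = R_i$. Let $I$ be
the kernel of the action of $N_{i-1}$ on $\kappa(R_{i-1})$. By (F1), $I$
contains $P_i$. Since $N_{i-1}$ acts faithfully on $E$, the group $I$ is the
inertia group of $R_{i-1}$ in the Galois extension $E/E^{N_{i-1}}$. The
residue characteristic is $p$, so $I$ has a unique Sylow $p$-subgroup, namely
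the ramification group; see~\cite[Section 5.3]{ep}. This subgroup contains
$P_i$. It is normal in $N_{i-1}$, because $I$ is. Therefore
\[ P_i \subseteq O_p(N_{i-1}) = P_{i-1} \, , \]
which is impossible in a radical chain.

Let $\ell$ be the residue field of the ring $R_i \cap k$, which does not
depend on $i$ by (F2). For $i \geqslant 1$, the image of $R_i$ in
$\kappa(R_{i-1})$ is a proper valuation ring containing $\ell$, with residue
field $\kappa(R_i)$. Hence
$\trdeg_\ell \kappa(R_i) < \trdeg_\ell \kappa(R_{i-1})$. It follows that
\[ r \leqslant \trdeg_\ell \kappa(R_0) \leqslant \trdeg_k(E) \, . \qedhere \]
\end{proof}

In the setting of Theorem~\ref{thm.main2}, Proposition~\ref{prop.down}
gives a fixed flag of $k(X)/k$. Restricting it to $E$ and applying
Proposition~\ref{prop.count}, we obtain $\trdeg_k(E) \geqslant r$. This
proves the theorem. \qed

\medskip
{\bf VII. Proofs of Theorems~\ref{thm.main1} and~\ref{thm.main3}.}
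We need two radical chains.

Let $V = \F_q^{n+1}$, with basis $e_1, \dots, e_{n+1}$, and let $V_i$ be the
span of $e_1, \dots, e_i$. For $0 \leqslant i \leqslant n$, let
$N_i \subset \SL_{n+1}(\F_q)$ be the subgroup preserving each of
$V_1, \dots, V_i$. The composition factors of $V$ as an $N_i$-module are
\[ V_1, \ V_2/V_1, \ \dots, \ V_i/V_{i-1}, \ V/V_i \, . \]
The elements of $N_i$ acting trivially on all of them form a normal
$p$-subgroup $P_i$. Conversely, a normal $p$-subgroup acts trivially on every
simple module in characteristic $p$. Thus $P_i = O_p(N_i)$, and $P_0 = 1$.
The transvection which sends $e_{i+1}$ to $e_{i+1} + e_i$ and fixes the other
basis vectors lies in $P_i$ but not in $P_{i-1}$. So this is a radical
$p$-chain of length $n$. Passing to the quotient by a central subgroup of
order prime to $p$ maps each $O_p(N_i)$ isomorphically onto the largest normal
$p$-subgroup of the image of $N_i$. Hence $\PSL_{n+1}(\F_q)$ also has a radical
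$p$-chain of length $n$.

Next, for $0 \leqslant i \leqslant r$ consider the subgroups
\[ P_i = \langle (1 \; 2), \, (3 \; 4), \dots, (2i-1 \;\; 2i) \rangle
\quad \text{and} \quad N_i = P_i \times \Sym_{2r+1-2i} \]
of $\Sym_{2r+1}$, where the second factor permutes the remaining letters.
A symmetric group of odd degree has no non-trivial normal $2$-subgroup, so
$O_2(N_i) = P_i$. Hence $\Sym_{2r+1}$ has a radical $2$-chain of length $r$.

\smallskip
To prove Theorem~\ref{thm.main1}(b), embed $\Cr_m(k')$ in
$\Cr_m(\overline{k'})$ and apply Theorem~\ref{thm.main2} to $X = \bbP^m$ and
$G = \PSL_{n+1}(\F_q)$. Part (a) follows, since $\Cr_n(k)$ contains
$\PSL_{n+1}(\F_p)$. \qed

\smallskip
We turn to Theorem~\ref{thm.main3}. Set $r = \lfloor (m-1)/2 \rfloor$, so
that $\Sym_{2r+1} \subseteq \Sym_m$. In part (a), Theorem~\ref{thm.main2}
gives $r \leqslant d$, which is equivalent to $m \leqslant 2d+2$.

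For the lower bounds in (b) and (c) we may assume that $k$ is algebraically
closed. Let $W$ be a faithful representation of $\Sym_m$, respectively of
$\GL_n(\F_2) = \SL_n(\F_2)$. Apply the second assertion of
Theorem~\ref{thm.main2} to $X = \bbP(W \oplus k)$, with $G = \Sym_{2r+1}$,
respectively $G = \SL_n(\F_2)$. This gives $\ed_k(\Sym_m) \geqslant r$ and
$\ed_k(\GL_n(\F_2)) \geqslant n-1$.

For the upper bound in (c), let $k$ be any field of characteristic $2$. The
group $\GL_n(\F_2)$ contains no non-trivial scalars. It therefore acts
faithfully on the subfield $k(\bbP^{n-1})$ of $k(\bbA^n)$, and so
$\ed_k(\GL_n(\F_2)) \leqslant n-1$. The last assertion follows from the
isomorphism $\Alt_8 \simeq \GL_4(\F_2)$. \qed

\medskip
{\bf VIII. Concluding remarks.}
(1) When $\Char(k) = p$, the condition $P_0 = O_p(N_0)$ can be dropped from
Theorem~\ref{thm.main2}, provided that we keep $P_0 = 1$. Indeed, in this case
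the flag we constructed consists of rings containing $k$, so we may replace its
first term by $E$. The inclusion $E \supseteq R_1$ is strict because
$P_1 \neq 1$ acts faithfully on $E$, and the rest of the proof is unchanged.
This applies to the affine group $N_0 = N_1 = \F_p^n \rtimes \GL_n(\F_p)$, with
$P_1 = \F_p^n$ and the chain continued by flag stabilizers as in Section~VII.
The chain has length $n$. Hence even the polynomial automorphism group
$\Aut(\bbA^n_k)$ does not embed in $\Cr_m(k)$ for $m < n$.

(2) Let $G$ be a finite simple group of Lie type in characteristic $p$, whose
$BN$-pair has rank $r$. A maximal chain of parabolic subgroups, together with
their unipotent radicals, is a radical $p$-chain of length $r$. By
Theorem~\ref{thm.main2}, $G$ does not embed in $\Cr_m(k)$ if $m < r$ and
$\Char(k) = p$.

(3) In characteristic $2$ the bound of Theorem~\ref{thm.main3}(a) is attained
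for $d = 2$. The automorphism group of the Fermat cubic surface is then
$\operatorname{PSU}_4(\F_2)$, which contains $\Sym_6$; see~\cite{dd}. We do
not claim that the bound is sharp for large $d$. The examples in
characteristic zero given in~\cite{ejm} have $m$ close to $d + \sqrt{2d}$.

(4) Our argument does not compare Cremona groups over fields of two different
positive characteristics. It also gives no information about $p$-groups in
characteristic $p$, because the dimension count rests on $p$-subgroups which
fail to be normal. For the questions that arise for cyclic $p$-groups,
see~\cite[Section 8]{dolgachev}.

\begin{thebibliography}{9999}

\bibitem[BRV]{brv}
P.~Brosnan, Z.~Reichstein and A.~Vistoli, {\em Essential dimension in mixed
characteristic}, Doc. Math. {\bf 23} (2018), 1587--1600.

\bibitem[BR]{br}
J.~Buhler and Z.~Reichstein, {\em On the essential dimension of a finite
group}, Compositio Math. {\bf 106} (1997), 159--179.

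\bibitem[Ca]{cantat}
S.~Cantat, {\em Morphisms between Cremona groups, and characterization of
rational varieties}, Compos. Math. {\bf 150} (2014), 1107--1124.

\bibitem[CX]{cx}
S.~Cantat and J.~Xie, {\em Algebraic actions of discrete groups: the $p$-adic
method}, Acta Math. {\bf 220} (2018), 239--295.

\bibitem[De]{debarre}
O.~Debarre, {\em Vari\'et\'es rationnellement connexes}, S\'eminaire Bourbaki,
Exp.~905, Ast\'erisque {\bf 290} (2003), 243--266.

\bibitem[dJS]{djs}
A.~J.~de Jong and J.~Starr, {\em Every rationally connected variety over the
function field of a curve has a rational point}, Amer. J. Math. {\bf 125}
(2003), 567--580.

\bibitem[Do]{dolgachev}
I.~Dolgachev, {\em The essential and Cremona dimensions of a group},
arXiv:2507.15096.

\bibitem[DD]{dd}
I.~Dolgachev and A.~Duncan, {\em Automorphisms of cubic surfaces in positive
characteristic}, Izv. Math. {\bf 83} (2019), no.~3.

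\bibitem[ER]{er}
O.~Edens and Z.~Reichstein, {\em Essential dimension of symmetric groups in
prime characteristic}, arXiv:2308.10096.

\bibitem[EP]{ep}
A.~J.~Engler and A.~Prestel, {\em Valued fields}, Springer Monographs in
Mathematics, Springer, Berlin, 2005.

\bibitem[EJM]{ejm}
L.~Esser, L.~Ji and J.~Moraga, {\em Symmetries of Fano varieties},
J. Reine Angew. Math. {\bf 819} (2025).

\bibitem[FJ]{fj}
M.~D.~Fried and M.~Jarden, {\em Field arithmetic}, third edition, Springer,
Berlin, 2008.

\bibitem[GHS]{ghs}
T.~Graber, J.~Harris and J.~Starr, {\em Families of rationally connected
varieties}, J. Amer. Math. Soc. {\bf 16} (2003), 57--67.

\bibitem[Ha]{haution}
O.~Haution, {\em Fixed point theorems involving numerical invariants},
Compos. Math. {\bf 155} (2019), 260--288.

\bibitem[Ka]{kang}
M.-c.~Kang, {\em Essential dimensions of finite groups}, arXiv:math/0611673.

\bibitem[Ko]{kollar}
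J.~Koll\'ar, {\em Rational curves on algebraic varieties}, Ergeb. Math.
Grenzgeb. (3) {\bf 32}, Springer, Berlin, 1996.

\bibitem[KZ]{kz}
J.~Koll\'ar and Z.~Zhuang, {\em Essential dimension of isogenies},
arXiv:2402.15362.

\bibitem[RY]{ry}
Z.~Reichstein and B.~Youssin, {\em Essential dimensions of algebraic groups
and a resolution theorem for $G$-varieties}, with an appendix by J.~Koll\'ar
and E.~Szab\'o, Canad. J. Math. {\bf 52} (2000), 1018--1056.

\bibitem[Ro]{robinson}
G.~R.~Robinson, {\em Local structure, vertices and Alperin's conjecture},
Proc. London Math. Soc. (3) {\bf 72} (1996), 312--330.

\bibitem[Se]{serre}
J.-P.~Serre, {\em Galois cohomology}, Springer, Berlin, 1997.

\bibitem[Xu]{xu}
J.~Xu, {\em A remark on the rank of finite $p$-groups of birational
automorphisms}, C. R. Math. Acad. Sci. Paris {\bf 358} (2020), 827--829.

\end{thebibliography}
\end{document}
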